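\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\arsinh}{arsinh}

\title{The optimal passage from resolvent bounds\\ to semigroup bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best bound on the norm of a Hilbert space semigroup that
follows from an a priori majorant and from resolvent bounds in half-planes.
In general it is given by a minimization over partitions of unity. For one
half-plane, and a majorant that does not already have a better decay, it is
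given by a scalar differential equation. We also find the exact order of
growth allowed by a large class of resolvent bounds near the imaginary axis.
In particular, the Kreiss condition with constant $K>1$ allows the growth
$t^{1-(K-\sqrt{K^2-1})^2}$ and no more, both for semigroups and for powers of
an operator.
\end{abstract}

\section{Introduction}

Throughout, $S(t)=e^{tA}$, $t\ge0$, is a strongly continuous semigroup on a
complex Hilbert space $\mathcal H$. We consider two kinds of information
about it. The first is a majorant
\begin{equation}\label{maj}
\|S(s)\|\le m(s),\quad s\ge 0,
\end{equation}
where $m=e^{\mu}$ is continuous and positive, with $m(0)\ge1$. The second is
a resolvent bound, for some $\omega\in\R$ and $r(\omega)>0$:
\begin{equation}\label{res}
z\in\rho(A)\ \text{ and }\ \|(z-A)^{-1}\|\le \frac1{r(\omega)}\,,
\quad\text{whenever }\Re z\ge\omega .
\end{equation}
By the Gearhart--Pr\"uss--Huang--Greiner theorem
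(\cite{EnNa}, Theorem V.1.11), \eqref{res} implies
$\|S(t)\|=\mathcal O(e^{\omega t})$. Helffer and Sj\"ostrand made this
quantitative.

\begin{theo}[\cite{HS1}]\label{thHS}
Under \eqref{maj} and \eqref{res}, if $a,\tilde a>0$ and $a+\tilde a=t$, then
\begin{equation}\label{HS}
\|S(t)\|\le\frac{e^{\omega t}}
{r(\omega)\,\|e^{\omega\cdot}/m\|_{L^2(0,a)}\,
\|e^{\omega\cdot}/m\|_{L^2(0,\tilde a)}}\,.
\end{equation}
\end{theo}

Let us recall the later improvements, normalized to $\omega=0$, $r(0)=1$.
For $m=1$, Wei \cite{Wei} obtained $\|S(t)\|\le e^{\pi/2-t}$. For $m\in C^1$,
let $u$ solve
\begin{equation}\label{ricHS}
u'=1+2\mu'u+u^2,\quad u(0)=0,
\end{equation}
and let $a^*\le+\infty$ be the first time at which $u=1$. It is shown in
\cite{HS2} (where $1/u$ is called $\psi_0$) that
\begin{equation}\label{HS2}
\|S(t)\|\le e^{a+\tilde a-t}\,\frac{m(a)m(\tilde a)}{\sqrt{u(a)u(\tilde a)}}\,,
\qquad 0<a,\tilde a\le a^*,\quad a+\tilde a<t .
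\end{equation}
Helffer, Sj\"ostrand and Viola \cite{HSV} used the differentiation operator
on an interval to discuss the optimality of Wei's constant. They also studied
what is gained by iterating \eqref{HS2} together with the semigroup law.

Other works assume \eqref{res} for all small $\omega>0$. Then \eqref{HS}
gives $\|S(t)\|=\mathcal O(e^{\Phi(t)})$, where
\begin{equation}\label{Phi}
e^{\Phi(t)}=\inf_{0<\omega\le1}\frac{e^{\omega t}}{r(\omega)}
\le\frac{e}{r(1/t)}\,,\quad t\ge1;
\end{equation}
see \cite{HS1,RoVe}. Dell'Oro, Farina and Pata \cite{DFP} divided the last
bound by $(\int_{1/t}^1r(\omega)^2\omega^{-3}d\omega)^{1/2}$. Under the Kreiss
condition $r(\omega)=\omega/K$, Arnold \cite{Ar} recently proved
\begin{equation}\label{Arn}
\|S(t)\|=\mathcal O(t^{1-\varepsilon}),\qquad
\varepsilon=\tfrac12\log_2\big(1+(2eK)^{-2}\big);
\end{equation}
see \cite{CLR} for another proof of a polynomial gain. Exponents arbitrarily
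close to $1$ occur if $K$ is allowed to be large \cite{EiZw,STW,BoMu}.

\medskip
\textbf{Our aim is to find the bound that cannot be improved any further.}
Given $m$, a set $\Omega\subset\R$ and a function
$r:\Omega\to\,]0,\infty[$, put
\[
N(t)=\sup\|S(t)\|,
\]
where the supremum is over all semigroups, on all Hilbert spaces, that satisfy
\eqref{maj} and, for every $\omega\in\Omega$, \eqref{res}. This class is stable
under arbitrary orthogonal sums. Hence it contains one semigroup with
$\|S(t)\|=N(t)$ for all $t$ simultaneously.

We start with the setting of Theorem \ref{thHS}: $\Omega=\{\omega\}$ and
$r=r(\omega)$. Put $\nu(s)=\mu(s)+(r-\omega)s$ and define $Q$ on $[0,\infty[$ by
\begin{equation}\label{defQ}
Q'=r\,\big(e^{-\nu}-e^{\nu}Q\big)_+^2,\qquad Q(0)=0 .
\end{equation}
For fixed $t>0$, we call a number $L\le\nu(t)$ \emph{feasible} if the intervals
$J_L(s)=[L-\nu(t-s),\nu(s)]$, $0<s<t$, are non-empty and the equation
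\begin{equation}\label{ode}
\zeta'(s)=-2r\sinh^2\dist\big(\zeta(s),J_L(s)\big)
\end{equation}
has a real solution on all of $]0,t[$. Let $L(t)$ be the supremum of the
feasible numbers.

\begin{theo}\label{th1}
Let $\Omega=\{\omega\}$ and $t>0$.

\noindent{\rm(a)} For all $a,\tilde a>0$ with $a+\tilde a\le t$,
\begin{equation}\label{main1}
N(t)\le e^{(\omega-r)t+L(t)}\le\frac{e^{(\omega-r)t}}{\sqrt{Q(a)Q(\tilde a)}}\,.
\end{equation}
{\rm(b)} If $\nu$ is subadditive and $\nu\ge0$, then
$N(t)=e^{(\omega-r)t+L(t)}$.

\noindent{\rm(c)} If $\nu$ is subadditive and non-decreasing, then
\[
N(t)=\min\Big(m(t),\ \frac{e^{(\omega-r)t}}{Q(t/2)}\Big).
\]
\end{theo}

\begin{remark}
Subadditivity is no restriction in (b). By the semigroup law, $N$ does not
change if $\nu$ is replaced by
$\inf\{\sum\nu(s_i);\ s_i\ge0,\ \sum s_i=s\}$. When $\nu\ge0$ this function is
again continuous: to pass from $s$ to a nearby value, lengthen one $s_i$, or
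drop some of them and shorten one. The condition $\nu\ge0$ means that
$m(s)\ge e^{(\omega-r)s}$.
\end{remark}

The next result needs no condition on $m$ and allows many half-planes. Let
$\mathcal F_t$ be the set of Lipschitz functions on $[0,t]$ that vanish at both
end points and are positive in between. For $F\in\mathcal F_t$ and
$\omega\in\Omega$, define $I_\omega(F)\in\,]-\infty,+\infty]$ by
\[
I_\omega(F)=\int_0^t\Big(\omega F+\frac{F'}2\arsinh\frac{F'}{2r(\omega)F}
-\sqrt{r(\omega)^2F^2+F'^2/4}\,\Big)ds .
\]
A \emph{partition of unity} will mean a finite, possibly empty, family of pairs
$(\omega_j,F_j)\in\Omega\times\mathcal F_t$, together with a finite measure
$\gamma\ge0$ on $\Delta=\{(x,y);\ 0\le x\le y\le t\}$, such that
\begin{equation}\label{pou}
\sum_jF_j(s)+\int_\Delta1_{]x,y[}(s)\,d\gamma(x,y)=1
\quad\text{for almost every }s\in\,]0,t[\,.
\end{equation}

\begin{theo}\label{th2}
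Let $\Omega$ be bounded. For every $m$, every $r$ and every $t>0$,
\begin{equation}\label{main2}
\ln N(t)=\inf\Big(\sum_jI_{\omega_j}(F_j)+\int_\Delta\ln m(y-x)\,d\gamma(x,y)\Big),
\end{equation}
where the infimum is over all partitions of unity.
\end{theo}

This formula is variational, and we do not claim a closed form for arbitrary
data. For resolvent bounds that degenerate at the imaginary axis, we can find
the optimal growth explicitly, up to a constant factor.

\begin{theo}\label{th3}
Let $\Omega=\,]0,1]$. Assume that $r(\omega)/\omega$ is continuous, of bounded
variation, and has supremum $\vartheta<1$. Put
\[
\kappa(\omega)=\sqrt{1-\frac{r(\omega)^2}{\omega^2}}\,,\qquad
\epsilon=\frac{1-\kappa}{1+\kappa}\,,\qquad
U(t)=\exp\int_{1/t}^1\epsilon(\omega)\frac{d\omega}{\omega}\,.
\]
{\rm(a)} If \eqref{res} holds for all $\omega\in\Omega$, then
\[
\|S(t)\|\le C\,\frac{e^{\Phi(t)}}{U(t)}\le\frac{Ce}{r(1/t)U(t)}\,,\quad t\ge1,
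\]
where $C$ depends only on $r$ and on a bound $M$ for $\|S(s)\|$, $0\le s\le1$.

\noindent{\rm(b)} Assume also that $r$ is non-decreasing and that
$r(\omega)/r(\omega/2)$ is bounded. For every $\alpha>0$ there are $c>0$ and a
semigroup satisfying \eqref{res} for all $\omega\in\Omega$, as well as
$\|S(s)\|\le e^{\alpha s}$ for $s\ge0$, such that
\[
\|S(t)\|\ge\frac{c}{r(1/t)U(t)}\,,\quad t\ge1 .
\]
\end{theo}

The proofs start from Plancherel's formula, which shows that the norm of an
orbit is a weight in a scalar Hardy inequality. This idea comes from
\cite{HS1,Wei,HS2} and is also present in \cite{Ar}. The point here is that
nothing is lost in this step, because each such weight defines a translation
semigroup that satisfies the original assumptions. We then solve the scalar
problem.

Several other ingredients are classical. The link between Hardy inequalities
and Riccati equations can be found in \cite{Be}. The convexity behind Theorem
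\ref{th2} is of the kind found by Kingman \cite{Ki}, and the duality argument is
modelled on Kantorovich's. Weighted shifts and translations serve as examples
for the Kreiss condition in \cite{BoMu,CLR}. An exact constant for a weighted
translation, in the related problem of lower bounds on $z-A$ for $\Re z<0$,
appears in \cite{MSV}.

\section{Applications: explicit optimal bounds}

\subsection{Comparison with the earlier estimates}

Put $u=e^{2\nu}Q$. For $s>0$ we have $u>0$, so \eqref{defQ} gives
\[
(e^{2rs}Q)'=r\,\frac{e^{2\omega s}}{m^2}\big(2u+(1-u)_+^2\big)
>r\,\frac{e^{2\omega s}}{m^2}\,.
\]
Integrating, we see that the last member of \eqref{main1} is always strictly
smaller than the bound \eqref{HS}.

If $m\in C^1$, then
\begin{equation}\label{equ}
u'=2\nu'u+r(1-u)_+^2 .
\end{equation}
For $\omega=0$, $r=1$ this is \eqref{ricHS} as long as $u\le1$. Thus
\eqref{HS2} is the case $a,\tilde a\le a^*$ of \eqref{main1}. Removing this
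restriction is a strict gain as soon as $\nu(s)<\nu(a^*)$ for some $s>a^*$,
since $Q$ then increases beyond $Q(a^*)=e^{-2\nu(a^*)}$.

\subsection{The sharp form of the Gearhart--Pr\"uss theorem}

For $\beta>-1$, put
\[
G(\beta)=\exp\int_0^1\frac{2(1+\beta)\,du}{1+2\beta u+u^2}\,.
\]
Thus $G(0)=e^{\pi/2}$, $G(1)=e^2$, and $G(\beta)\to\infty$ when
$\beta\to\infty$.

\begin{prop}\label{propGP}
Let $\Omega=\{\omega\}$ and $m(t)=\widehat Me^{\widehat\omega t}$, where
$\widehat M\ge1$ and $\beta:=(\widehat\omega-\omega)/r>-1$. Then
\[
N(t)=\min\big(\widehat Me^{\widehat\omega t},\
\widehat M^2G(\beta)e^{(\omega-r)t}\big),\quad t>0 .
\]
\end{prop}

\begin{proof}
Here $\nu(s)=\ln\widehat M+r(1+\beta)s$, so Theorem \ref{th1}(c) applies. By
\eqref{equ}, $u$ reaches $1$ at the time $a^*$ given by
$e^{2r(1+\beta)a^*}=G(\beta)$. After that time $1/Q=\widehat M^2G(\beta)$. For
$t\le2a^*$ we have $1/Q(t/2)\ge\widehat M^2G(\beta)\ge e^{\nu(t)}$, so both
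minima equal $m(t)$.
\end{proof}

The upper bound in this proposition follows from \cite{HS2}; the new part is
the equality. For $\beta>0$ it shows that the best constant in
$\|S(t)\|\le Me^{\omega t}$ is
$M=\widehat M(\widehat MG(\beta))^{\beta/(1+\beta)}$. The constant obtained in
\cite{HS1} is $\widehat M(1+2\widehat M\beta)$.

\subsection{Resolvent bounds near the imaginary axis}

\begin{cor}\label{corK}
Let $K>1$ and $\epsilon_K=(K-\sqrt{K^2-1})^2$. If
$\|(z-A)^{-1}\|\le K/\Re z$ for $\Re z>0$, then
$\|S(t)\|=\mathcal O(t^{1-\epsilon_K})$ when $t\to\infty$. For every $K>1$
there is such a semigroup with $\|S(t)\|\ge c\,t^{1-\epsilon_K}$, $t\ge1$,
where $c>0$.
\end{cor}

\begin{proof}
For $r(\omega)=\omega/K$ we have $\epsilon=\epsilon_K$ and
$U(t)=t^{\epsilon_K}$. In Theorem \ref{th3}(b) take $\alpha=1-1/K$. For
$\Re z\ge1$ we then have
$\|(z-A)^{-1}\|\le(\Re z-\alpha)^{-1}\le K/\Re z$.
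\end{proof}

The gain in \eqref{Arn} is less than $1/40$ for every $K\ge1$. The true gain
$\epsilon_K$ is larger than $1/(4K^2)$ and tends to $1$ when $K\to1$, in
agreement with the Hille--Yosida theorem.

Since $\epsilon=r^2/(4\omega^2)+\mathcal O(r^4/\omega^4)$, we also see that,
under the assumptions of Theorem \ref{th3}(b), the bound
$\mathcal O(1/r(1/t))$ is optimal if and only if
$\int_0^1r(\omega)^2\omega^{-3}d\omega<\infty$. This is the case for
$r(\omega)=\omega^k/K$ with $k,K>1$. For
$r(\omega)=\omega/(K\sqrt{\ln(e/\omega)})$, $K>1$, the optimal growth is
\[
t\,(\ln t)^{\frac12-\frac1{4K^2}},
\]
while \cite{DFP} gives $t(\ln t/\ln\ln t)^{1/2}$.

\section{Two concrete examples}

In this section $\Omega=\{0\}$ and $r=1$.

\subsection{A damped transport operator}

By Proposition \ref{propGP}, Wei's bound is attained at every time
$t\ge\pi/2$. The operators responsible for this are simple. Let $T>\pi/2$, let
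$W$ be the characteristic function of $[\pi/4,T-\pi/4]$, and let
$A=-\partial_x-W$ on $L^2(0,T)$, with the Dirichlet condition at $0$. It
generates a contraction semigroup, and $\|S(t)\|=e^{\pi/2-T}$ for
$T-\pi/4\le t<T$. The function $\xi$ equal to $\tan x$, $1$, $\cot(T-x)$ on the
three successive intervals solves $\xi'=-2W\xi+1+\xi^2$. Lemma \ref{lemV}
below, in the form \eqref{xi}, then gives $\|(z-A)^{-1}\|\le1$ for
$\Re z\ge0$.

\subsection{An oscillating majorant}

Let $k>0$, define $a^*$ by $e^{2ka^*}=G(k-1)$, and take
\[
m(s)=e^{\nu(s)-s},\qquad \nu(s)=k\dist(s,4a^*\mathbb Z).
\]
This $m$ is submultiplicative. The right hand side of \eqref{HS2} only involves
$m$ on $[0,a^*]$, so it is the same as for the majorant $e^{(k-1)s}$. By
Proposition \ref{propGP} it is therefore at least
$e^{-t}\min(e^{kt},e^{2ka^*})\ge m(t)$. Hence no iteration of \eqref{HS2} and of
the semigroup law improves on $m$, for which $\limsup e^tm(t)=G(k-1)$.

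On the other hand $\lim_{s\to\infty}Q(s)\ge1$. Otherwise $Q'$ would be bounded
from below on a fixed neighbourhood of each zero of $\nu$, and $Q$ would be
unbounded. By \eqref{main1} and the scalar example $A=-1$, we get
\[
\lim_{t\to\infty}e^tN(t)=1 .
\]
The factor gained, $G(k-1)$, can be made arbitrarily large.

\section{Proofs of the main results}

\subsection{Reduction to scalar weights}

Fix $t>0$ and equip $[0,t]$ with the measure $d\bar s=ds+\delta_0+\delta_t$. A
\emph{weight} is a real function $\phi\in L^\infty(d\bar s)$; in particular
$\phi(0)$ and $\phi(t)$ are defined. On $L^2(]0,t[,ds)$ consider the compact
operator
\[
V_\omega(\phi)f(y)=\int_0^ye^{\phi(y)-\phi(x)-\omega(y-x)}f(x)\,dx .
\]
We call $\phi$ \emph{admissible} if
\begin{gather}
\phi(y)-\phi(x)\le\mu(y-x)\quad\text{for $d\bar s\otimes d\bar s$-almost all }x<y,
\label{W1}\\
\|V_\omega(\phi)\|\le1/r(\omega)\quad\text{for all }\omega\in\Omega .\label{W2}
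\end{gather}

\begin{prop}\label{propred}
{\rm(a)} Let $S$ satisfy \eqref{maj}, and \eqref{res} for all
$\omega\in\Omega$. If $S(t)v\ne0$, then $\phi(s)=\ln\|S(s)v\|$ is a continuous
admissible weight.

\noindent{\rm(b)} If $\Omega$ is bounded, then $N(t)\ge e^{\phi(t)-\phi(0)}$ for
every admissible weight $\phi$.
\end{prop}

\begin{proof}
(a) The orbit does not vanish on $[0,t]$, and \eqref{W1} follows from the
semigroup law. By \eqref{res} and Plancherel's formula
(\cite{HS1}, Section 4.1), the operator
$Eg(y)=\int_{-\infty}^yS(y-x)g(x)dx$ satisfies
\[
\|e^{-\omega\cdot}Eg\|_{L^2(\R;\mathcal H)}\le
r(\omega)^{-1}\|e^{-\omega\cdot}g\|_{L^2(\R;\mathcal H)}
\]
for continuous $g$ with compact support. Take
$g(x)=f(x)e^{\omega x-\phi(x)}S(x)v$ with $f\in C_c(]0,t[)$. Then
$e^{-\omega x}\|g(x)\|=|f(x)|$, and
$e^{-\omega y}\|Eg(y)\|=|V_\omega(\phi)f(y)|$ for $0<y<t$. This gives
\eqref{W2}.

(b) For almost every $s\le t/2$, we can integrate
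$\phi(x+s)-\phi(x)\le\mu(s)$ over $0<x<t-s$. By continuity of $\mu$ we get
$\mu(s)\ge-Cs$ on $[0,t/2]$, where $C=4\|\phi\|_\infty/t$.

Let $\delta>0$ and $\phi_1(s)=\phi(s)-\delta s$. This weight satisfies
\eqref{W1}. The kernel of $V_\omega(\phi_1)$ is strictly smaller than that of
$V_\omega(\phi)$ for $x<y$, and its norm is attained at a non-negative function.
So $\|V_\omega(\phi)\|-\|V_\omega(\phi_1)\|>0$. By continuity in $\omega$, this
difference has a positive lower bound on $\Omega$.

Let $\varpi$ be the modulus of continuity of $\mu$ on $[0,2t]$. For
$0<h<t/2$, put
\[
\phi_2(s)=\begin{cases}
\phi_1(0)+\varpi(h)+C(h-s),&0\le s\le h,\\
\phi_1(s),&h<s<t,\\
\phi_1(t)-\varpi(h)-C(s-t),&t\le s\le t+h.
\end{cases}
\]
Then $\phi_2(y)-\phi_2(x)\le\mu(y-x)$ for almost all $x<y$. If $x,y$ lie in the
same end interval, this follows from $\mu(s)\ge-Cs$. Otherwise we use
\eqref{W1} for $\phi_1$, with $x$ replaced by $0$ if $x\le h$ and $y$ replaced
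by $t$ if $y\ge t$; each replacement changes $\mu(y-x)$ by at most
$\varpi(h)$. When $h\to0$, the kernel of $V_\omega(\phi_2)$ tends to that of
$V_\omega(\phi_1)$ in $L^2(\R^2)$, uniformly for $\omega\in\Omega$. Hence
$\phi_2$ satisfies \eqref{W2} on $[0,t+h]$ for small $h$.

On $L^2(0,t+h)$, define
\[
S(s)f(y)=1_{y>s}\,e^{\phi_2(y)-\phi_2(y-s)}f(y-s).
\]
This semigroup is similar to the nilpotent translation semigroup. We have
$\|S(s)\|\le m(s)$ for almost every $s$, hence for every $s$ by strong
continuity. The resolvent is entire, with kernel
$1_{x<y}\,e^{\phi_2(y)-\phi_2(x)-z(y-x)}$. For $\Re z\ge\omega$ its norm is thus
at most $\|V_\omega(\phi_2)\|$, which proves \eqref{res}. Finally, functions
supported in $[0,h]$ show that
\[
\ln\|S(t)\|\ge\phi(t)-\phi(0)-\delta t-2\varpi(h)-Ch .
\]
Let $h\to0$ and then $\delta\to0$.
\end{proof}

\begin{lemma}\label{lemV}
Let $\phi$ be a weight, $\omega\in\Omega$ and $r=r(\omega)$. The following are
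equivalent.
\begin{itemize}
\item[\rm(i)] $\|V_\omega(\phi)\|\le1/r$.
\item[\rm(ii)] There is a non-increasing function $\psi:\,]0,t[\,\to\R$ with
$\psi'\le-r\cosh2(\phi-\omega s-\psi)$ almost everywhere.
\item[\rm(iii)] $-\int_0^tF'\phi\,ds\le I_\omega(F)$ for all
$F\in\mathcal F_t$.
\end{itemize}
In {\rm(ii)} one can take $\psi$ locally Lipschitz.
\end{lemma}

\begin{proof}
Replacing $\phi$ by $\phi-\omega s$, we may assume that $\omega=0$. Write
$V=V_0(\phi)$ and $r_0=1/\|V\|$. There are non-zero $f,g\ge0$ with $g=r_0Vf$
and $f=r_0V^*g$. The Lipschitz functions $X=e^{-\phi}g$ and $Y=e^{\phi}f$
satisfy
\[
X'=r_0e^{-2\phi}Y,\qquad Y'=-r_0e^{2\phi}X,\qquad X(0)=Y(t)=0 .
\]
They are monotone and not identically zero, so $X(s)\asymp s$ and
$Y(s)\asymp t-s$. Put $\psi=\frac12\ln(Y/X)$, $\eta=\phi-\psi$ and
$F_0=XY\in\mathcal F_t$. Then
\begin{equation}\label{psi}
\psi'=-r_0\cosh2\eta,\qquad F_0'=-2r_0F_0\sinh2\eta .
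\end{equation}
Since (i) means $r_0\ge r$, we see that (i) implies (ii).

At the end points $\psi$ grows only logarithmically. So for
$F\in\mathcal F_t$ we can integrate by parts:
\begin{equation}\label{ibp}
-\int_0^tF'\phi\,ds=\int_0^t(-F'\eta-r_0F\cosh2\eta)\,ds .
\end{equation}
The integrand of $I_0(F)$ equals $\max_{b\in\R}(-F'b-rF\cosh2b)$, the maximum
being attained where $F'=-2rF\sinh2b$. Hence (i) implies (iii). For $F=F_0$,
\eqref{psi} shows that the integrand in \eqref{ibp} is this same maximum with
$r_0$ in place of $r$. The maximum is strictly decreasing in $r$, so (iii)
implies $r_0\ge r$, which is (i).

Finally let $\psi$ be as in (ii). Let $f\in L^2$ be real and vanish near $0$,
and put $a(s)=\int_0^se^{-\phi}f\,dx$. In the sense of measures,
\[
(a^2e^{2\psi})'\le2ae^{2\psi-\phi}f-ra^2(e^{4\psi-2\phi}+e^{2\phi})
\le\frac{f^2}r-r(Vf)^2 .
\]
Integration gives $r\|Vf\|\le\|f\|$, and (i) follows by density.
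\end{proof}

When $\phi$ is piecewise Lipschitz, it is convenient to put
$\xi=e^{2(\phi-\omega s-\psi)}$. Then (ii) holds if there is a positive,
piecewise locally Lipschitz function $\xi$ on $]0,t[$ such that
\begin{equation}\label{xi}
\xi'\ge2(\phi'-\omega)\xi+r(\omega)(1+\xi^2)\quad\text{almost everywhere,}
\end{equation}
and $\xi e^{-2\phi}$ has no downward jumps.

\subsection{Proof of Theorem \ref{th1}}

(a) Let $\phi$ be as in Proposition \ref{propred}(a), with $\|v\|=1$. Put
$\widetilde\phi=\phi+(r-\omega)s$ and $L=\widetilde\phi(t)$. By \eqref{W1},
$L\le\nu(t)$ and $\widetilde\phi(s)\in J_L(s)$. Take a locally Lipschitz $\psi$
from Lemma \ref{lemV} and put $\zeta_0=\psi+rs$. Then
\[
\zeta_0'\le-2r\sinh^2(\zeta_0-\widetilde\phi)
\le-2r\sinh^2\dist(\zeta_0,J_L).
\]
The solution of \eqref{ode} with $\zeta(t/2)=\zeta_0(t/2)$ is non-increasing.
By comparison, $\zeta(s)$ lies between $\zeta_0(t/2)$ and $\zeta_0(s)$, so it
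exists on $]0,t[$. Thus $L$ is feasible, which gives the first inequality in
\eqref{main1}.

Now let $L$ be any feasible number, with solution $\zeta$. Since
$\dist(\zeta,J_L)\ge(\zeta-\nu)_+$, the positive function $P=e^{-2\zeta}$
satisfies $P'\ge r(e^{-\nu}-e^\nu P)_+^2$. Hence $P\ge Q$. The function
$L-\zeta(t-s)$ also solves \eqref{ode}, so
\[
e^{-2L}=e^{-2\zeta(a)}\,e^{-2(L-\zeta(a))}\ge Q(a)Q(t-a)\ge Q(a)Q(\tilde a).
\]

(b) Let $L$ be feasible, with solution $\zeta$. Put $\widetilde\phi(0)=0$ and
$\widetilde\phi(t)=L$. For $0<s<t$, let $\widetilde\phi(s)$ be the point of
$J_L(s)$ closest to $\zeta(s)$:
\[
\widetilde\phi(s)=\min\big(\nu(s),\ \max(\zeta(s),\,L-\nu(t-s))\big).
\]
Each of the three functions on the right satisfies $f(y)-f(x)\le\nu(y-x)$ for
$x<y$. For $\zeta$ this holds because $\zeta'\le0\le\nu$, and for the other two
by subadditivity. The property is preserved by maxima and minima. It extends to
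$x=0$ and $y=t$, because $\widetilde\phi(s)\in J_L(s)$ and $L\le\nu(t)$. So
$\phi=\widetilde\phi+(\omega-r)s$ satisfies \eqref{W1}. Moreover
$\psi=\zeta-rs$ satisfies (ii) of Lemma \ref{lemV}, with equality. Proposition
\ref{propred}(b) gives $N(t)\ge e^{(\omega-r)t+L}$.

(c) Let $\chi=-\frac12\ln Q$, so that $\chi'=-2r\sinh^2((\chi-\nu)_+)$. In view
of (a) and (b), it suffices to show that $L=\min(\nu(t),2\chi(t/2))$ is
feasible. The intervals $J_L(s)$ are non-empty by subadditivity. For
$0<s\le t/2$,
\[
\chi(s)+\nu(t-s)\ge\chi(t/2)+\nu(t/2)\ge L/2+\nu(t)/2\ge L,
\]
so $\chi$ solves \eqref{ode} on $]0,t/2]$. The solution with $\zeta(t/2)=L/2$
stays between $L/2$ and $\chi$ for $s\le t/2$, hence exists on $]0,t/2]$. It
extends to $]0,t[$ by $\zeta(t-s)=L-\zeta(s)$. \qed

\subsection{Proof of Theorem \ref{th2}}

Let $D$ be the infimum in \eqref{main2}. Taking $\gamma=\delta_{(0,t)}$, we see
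that $D\le\mu(t)$. Testing against $\phi'$ for $\phi\in C^1$ and using density,
we find that \eqref{pou} is equivalent to
\begin{equation}\label{pou2}
\phi(t)-\phi(0)=-\sum_j\int_0^tF_j'\phi\,ds+\int_\Delta(\phi(y)-\phi(x))\,d\gamma,
\quad\phi\in C([0,t]).
\end{equation}
Proposition \ref{propred}(a) and Lemma \ref{lemV} now give $\ln N(t)\le D$.

For the converse we may assume that $D>-\infty$. Fix $\delta\in\,]0,1]$ and
pairs $(\omega_j,F_j)$, $1\le j\le n$, with $I_j:=I_{\omega_j}(F_j)<\infty$. We
claim that for some $\phi\in C([0,t])$ all the quantities
\begin{equation}\label{three}
\begin{gathered}
\phi(y)-\phi(x)-\mu(y-x),\quad(x,y)\in\Delta,\\
-\int_0^tF_j'\phi\,ds-I_j,\quad1\le j\le n,\qquad\qquad D-\phi(t)+\phi(0)
\end{gathered}
\end{equation}
are less than $\delta$.

Suppose not. As $\phi$ varies, \eqref{three} describes an affine subspace of
$C(\Delta)\times\R^{n+1}$. It misses the open convex set of elements whose
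values are all $<\delta$. By the Hahn--Banach and Riesz theorems, there is a
positive functional $(\gamma,c_1,\dots,c_n,c_0)$ of total mass $1$ which is
$\ge\delta$ on the subspace, hence constant there. This means that
\begin{gather*}
\sum_jc_jF_j+\int_\Delta1_{]x,y[}\,d\gamma=c_0\quad\text{almost everywhere},\\
\sum_jc_jI_j+\int_\Delta\mu(y-x)\,d\gamma\le c_0D-\delta .
\end{gather*}
If $c_0=0$, then all $c_j$ vanish and $\gamma$ is carried by the diagonal, so
$\mu(0)\le-\delta$. This contradicts $m(0)\ge1$. If $c_0>0$, we divide by $c_0$
and use the homogeneity of $I_\omega$ to get a partition of unity whose cost is
less than $D$. This is again impossible, and the claim follows.

Consider now the weights with $\phi(0)=0$ for which the quantities
\eqref{three} are $\le\delta$, the first one
$d\bar s\otimes d\bar s$-almost everywhere. They satisfy
\[
D-2-\mu(t-s)\le\phi(s)\le\mu(s)+1,
\]
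and form a non-empty weak-$*$ compact subset of $L^\infty(d\bar s)$. When
$\delta$ and the finite family of pairs vary, these sets have the finite
intersection property. A weight belonging to all of them satisfies \eqref{W1},
condition (iii) of Lemma \ref{lemV} for every $\omega\in\Omega$, and
$\phi(t)-\phi(0)\ge D$. Proposition \ref{propred}(b) gives $\ln N(t)\ge D$.
\qed

\subsection{A model weight on the half-line}

For the rest of this section, $r$ is as in Theorem \ref{th3}, and
$\kappa_0=\sqrt{1-\vartheta^2}$ denotes the infimum of $\kappa$. When
$r(\omega)/\omega$ is constant, \eqref{xi} holds with equality for
\[
\phi(x)=\frac{1-\epsilon}2\ln x,\qquad
\xi(x)=\frac{r(\omega)\,x}{\epsilon\,(1+(1+\kappa)\omega x)}\,.
\]
The next lemma adapts this to the general case.

\begin{lemma}\label{lemM}
There are $\omega_1\in\,]0,1]$, a function $q:\R\to\,]0,1]$ and a locally
Lipschitz function $\phi_*$ on $[1,\infty[$ such that
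\begin{equation}\label{M1}
e^{-2\phi_*(x)}\asymp\frac{q(\ln x)U(x)}x\,,\qquad\phi_*'(x)\le\frac1x\,,
\end{equation}
and such that the following holds for $0<\omega\le\omega_1$. We have
$q(\ln\frac1\omega)\ge r(\omega)^2/(2\omega^2)$, and \eqref{xi} with
$\phi=\phi_*$ has a positive locally Lipschitz solution $\xi_\omega$ on
$[1,\infty[$ satisfying
\begin{equation}\label{M2}
\xi_\omega(x)\le\frac{2r(\omega)x}{q(\ln x)}\,,\qquad\text{and}\qquad
\xi_\omega(x)\le\frac{2\omega}{r(\omega)}\ \text{ if }\omega x\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
We write $\tau=\ln x$ and denote $d/d\tau$ by a dot. Let $c=\kappa_0/2$ and
$\delta=c/13$. Choose $\omega_1$ so that the variation of $\kappa$ on
$]0,\omega_1]$ is at most $c/2$. Put
$q_*(\tau)=1-\kappa(\min(e^{-\tau},\omega_1))\in\,]0,1-2c]$ and
\[
h(\tau)=\int_\R e^{-\delta|\tau-\tau'|}\,|dq_*|(\tau'),\qquad
q=\Big(\frac\delta2e^{-\delta|\cdot|}\Big)*q_*+\frac32h .
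\]
Then $h$ is integrable and $h\le c/2$. The convolution differs from $q_*$ by at
most $h/2$, and its derivative is bounded by $\delta h/2$. Hence
\[
q_*+h\le q\le q_*+2h\le1-c,\qquad|\dot q|\le2\delta h,\qquad|\dot h|\le\delta h .
\]
Put
\[
\theta=h/q\in[0,1],\qquad b=2-q-c\theta\in[1,2],\qquad k=q/b .
\]
We have $|\dot q|\le2\delta\theta q$, $|\dot\theta|\le3\delta\theta$,
$|\dot b|\le5\delta\theta$ and $(1+k)b=2-c\theta$. Define $\phi_*$ by
\[
e^{-2\phi_*(x)}=\frac{k(\tau)}x\exp\int_0^\tau k(\tau')\,d\tau' .
\]
Now $0\le k-q_*/(2-q_*)\le5h$, and $q_*/(2-q_*)=\epsilon(e^{-\tau})$ for large
$\tau$. Also $2x\phi_*'=1-k-\dot k/k\le1+7\delta$. This proves \eqref{M1}.

Fix $\omega=e^{-\sigma}\le\omega_1$, and write $r=r(\omega)$ and $s=\omega x$.
Then $r^2/\omega^2=q_*(\sigma)(2-q_*(\sigma))\le2q(\sigma)$. Put
\[
R=\frac{q(\min(\tau,\sigma))}{q(\tau)}\,,\qquad B=bR,\qquad
\xi_\omega=\frac{rx}{k(1+sB)}\,.
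\]
Since $k\ge q/2$ and $kB=q(\min(\tau,\sigma))$, we have \eqref{M2}. After
multiplication by $x(1+sB)/(s\xi_\omega)$, the inequality \eqref{xi} becomes
$E_1+E_2\ge0$, where
\[
E_1=2-(1+k)B-\dot B,\qquad
E_2=\frac sk\,\big(kB-q_*(\sigma)\big)\big(2-kB-q_*(\sigma)\big).
\]
The last factor of $E_2$ lies in $[2c,2]$. In what follows, functions without
argument are evaluated at $\tau$.

If $s<1$, then $B=b$ and $E_1\ge(c-5\delta)\theta$. Moreover
\[
kB-q_*(\sigma)\ge q-q(\sigma)\ge-2\delta h\int_0^{\ln(1/s)}e^{\delta u}du
\ge-\frac{2\delta h}s\,.
\]
So $E_2\ge-8\delta\theta$, and $E_1+E_2\ge(c-13\delta)\theta=0$.

If $s>1$, then $R\le s^{2\delta}\le\sqrt s$, and
\[
R-1\le2\delta\theta\int_0^{\ln s}e^{\delta u}du\le4\delta\theta\sqrt s,\qquad
|\dot B|\le R\Big(|\dot b|+b\frac{|\dot q|}q\Big)\le9\delta\theta\sqrt s .
\]
Thus $E_1\ge-2(R-1)-|\dot B|\ge-17\delta\theta\sqrt s$. On the other hand
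$kB-q_*(\sigma)\ge h(\sigma)\ge hs^{-\delta}$ and $k\le q$, so
$E_2\ge2c\theta\sqrt s$. Again $E_1+E_2\ge0$.
\end{proof}

The remaining values of $\omega$ are harmless. Let
$0<\alpha\le(1-\vartheta)\omega_1$. If $\phi(s)-\alpha s$ is non-increasing,
Young's inequality gives
\begin{equation}\label{large}
\|V_\omega(\phi)\|\le\frac1{\omega-\alpha}\le\frac1{r(\omega)}\,,
\quad\omega_1\le\omega\le1 .
\end{equation}
We fix such an $\alpha$ and put $x_0=1/\alpha$. By Lemmas \ref{lemV} and
\ref{lemM}, the weight $\phi_*(x_0+\cdot)$ then satisfies \eqref{W2} on every
interval $[0,T]$.

\subsection{Proof of Theorem \ref{th3}(a)}\label{ssa}

By Proposition \ref{propred}(a), it is enough to prove the following. Let $t$
be large, and let $\phi$ be a weight satisfying \eqref{W2}, $\phi(0)=0$ and
\[
\phi(s)\le\ln M,\qquad\phi(t)-\phi(t-s)\le\ln M,\qquad0\le s\le1 .
\]
Then
\begin{equation}\label{goal}
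e^{\phi(t)}\le Ce^{\Phi(t)}/U(t).
\end{equation}
Bounded values of $t$ are covered by $\|S(t)\|\le M^{t+1}$. All constants below
depend only on $r$ and $M$.

\medskip\noindent\emph{Step 1: extension to the half-line.}
For a weight on $[0,T]$ written as $-\frac12\ln w$, the bounds
$\|V_\omega\|\le1/r$ and $\|V_\omega^*\|\le1/r$ mean respectively
\begin{align}
r^2\int_0^T\chi^2w^{-1}e^{-2\omega s}ds&\le\int_0^T\chi'^2w^{-1}e^{-2\omega s}ds,
&&\chi(0)=0,\label{H1}\\
r^2\int_0^T\chi^2we^{2\omega s}ds&\le\int_0^T\chi'^2we^{2\omega s}ds,
&&\chi(T)=0,\label{H2}
\end{align}
for real $\chi\in H^1(0,T)$. These two statements are therefore equivalent.
Define $w$ on $[0,\infty[$ by
\[
w^{-1}=e^{2\phi}1_{[0,t]}+e^{2\phi_*(x_0+\cdot)} .
\]
Since \eqref{H1} is linear in $w^{-1}$, it holds for all $T\ge t$ and
$\omega\in\Omega$. Hence so does \eqref{H2}. The function $U(s)/s$ is
non-increasing, so \eqref{M1} gives
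\begin{equation}\label{wb}
w\le C,\qquad w(s)\le CU(s)/s\ \text{ for }s\ge1,\qquad
w\ge1/C\ \text{ on }[0,1].
\end{equation}

\noindent\emph{Step 2: a differential inequality.}
For $0<\lambda=e^{-\tau}\le\kappa_0$, let
\[
W(\lambda)=\int_0^\infty we^{-\lambda s}ds,\qquad
y=-\frac{\lambda W'}W=\frac{d\ln W}{d\tau}>0 .
\]
Then $\lambda^2W''/W=\dot y+y+y^2$. Let $\omega=\omega(\lambda)$ be the smallest
solution of $2\kappa(\omega)\omega=\lambda$. It is increasing in $\lambda$, and
$\omega(\lambda)\asymp\lambda$. Put $\tilde\epsilon(\tau)=\epsilon(\omega)$ and
$\beta=(1+\kappa(\omega))\omega$, so that
\[
2\beta-2\omega=\lambda=(1-\tilde\epsilon)\beta,\qquad
r(\omega)^2=\tilde\epsilon\beta^2 .
\]
Let $\chi(s)=(1+\beta s)e^{-\beta s}$, for which
$\chi'=-\beta^2se^{-\beta s}$. Apply \eqref{H2} to $\chi-\chi(T)$ and let
$T\to\infty$. We get
$\tilde\epsilon(W-2\beta W'+\beta^2W'')\le\beta^2W''$, that is,
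\[
\lambda^2W''+2\tilde\epsilon\lambda W'-\tilde\epsilon(1-\tilde\epsilon)W\ge0 .
\]
In terms of $z=\tilde\epsilon-y$, this reads
\begin{equation}\label{ydot}
\dot y\ge z-z^2 .
\end{equation}

Let $\bar\epsilon=\sup\epsilon<1$. Since $z\le\bar\epsilon$, we have
$\dot y\ge(1-\bar\epsilon)z$ wherever $z>0$. The function $\tilde\epsilon$ has
bounded variation, and the chain rule for such functions gives the inequality
of measures
\[
d(z_+)\le|d\tilde\epsilon|-1_{z>0}\,\dot y\,d\tau
\le|d\tilde\epsilon|-(1-\bar\epsilon)z_+\,d\tau .
\]
As $0\le z_+\le1$, it follows that $\int z_+d\tau\le C$. Next,
$|\tilde\epsilon(\tau)-\epsilon(e^{-\tau})|$ is at most the variation of
$\epsilon(e^{-\cdot})$ on an interval of fixed length around $\tau$, so it is
integrable. Integrating $y\ge\tilde\epsilon-z_+$ and using
$W(\kappa_0)\ge1/C$, we obtain
\begin{equation}\label{WU}
W(\lambda)\ge U(1/\lambda)/C,\qquad0<\lambda\le\kappa_0 .
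\end{equation}

\noindent\emph{Step 3: conclusion.}
Take $\lambda=\Lambda/t$, where $\Lambda\ge2$ and $t\ge\Lambda/\kappa_0$. By
\eqref{WU} and \eqref{wb},
\[
W(\lambda)\ge\frac{U(t)}{C\Lambda}\,,\qquad
\int_{t/2}^\infty we^{-\lambda s}ds\le C\,\frac{U(t)}\Lambda\,e^{-\Lambda/2}.
\]
We fix $\Lambda$ large enough and get
\[
\int_0^{t/2}e^{-2\phi}ds\ge\int_0^{t/2}w\,ds\ge U(t)/C .
\]
The weight $\phi(t)-\phi(t-s)$ satisfies the same assumptions as $\phi$, since
its operator $V_\omega$ is unitarily equivalent to $V_\omega(\phi)^*$. Hence
also $\int_{t/2}^te^{2\phi}ds\ge e^{2\phi(t)}U(t)/C$.

For $f=e^{-\phi}1_{[0,t/2]}$ and $g=e^{\phi}1_{[t/2,t]}$ we have
$(V_\omega(\phi)f|g)\ge e^{-\omega t}\|f\|^2\|g\|^2$. By \eqref{W2},
\[
e^{\phi(t)}U(t)/C\le\|f\|\,\|g\|\le e^{\omega t}/r(\omega),\quad0<\omega\le1 .
\]
This is \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{th3}(b)}

We may decrease $\alpha$ so that \eqref{large} applies, and we keep
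$x_0=1/\alpha$. The weight will follow $\phi_*$ on $[x_0,\ell[$, jump down,
grow linearly on $[\ell,2\ell]$, and then be continued by symmetry. Here $\ell$
is large. Put
\[
q_\ell=q(\ln\ell),\qquad H=\frac{\sqrt{2q_\ell}}{\ell\,r(1/\ell)}\ge1 .
\]
The additional assumptions on $r$ give
$r(\omega)\le C_0(1+\omega\ell)^nr(1/\ell)$ for some $C_0$ and $n$. Writing
$s=\omega\ell$ and $P(s)=3C_0(1+s)^n$, we deduce
\begin{equation}\label{PH}
2r(\omega)\ell\le\frac{2r(\omega)\ell}{\sqrt{q_\ell}}\le\frac{P(s)}H\,.
\end{equation}
Taking $\omega=1$ shows that $H=\mathcal O(\ell^n)$.

Let $\eta\in\,]0,1/8]$ be a small constant, depending only on $P$ and
$\vartheta$. Define $p\ge0$ by $e^{2p\ell}=\max(1,\eta H)$. Then $p\le\alpha$
for large $\ell$. Put
\[
\phi(x)=\begin{cases}
\phi_*(x),&x_0\le x<\ell,\\
\phi_*(\ell)+\frac12\ln(\eta\sqrt{q_\ell})+p(x-\ell),&\ell\le x\le2\ell,\\
2\phi(2\ell)-\phi(4\ell-x),&2\ell\le x\le4\ell-x_0 .
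\end{cases}
\]
After a translation, this is a weight on $[0,t]$ with $t=4\ell-2x_0$. The
function $\phi(x)-\alpha x$ is non-increasing. This gives \eqref{W1} for the
majorant $e^{\alpha\cdot}$, and \eqref{W2} for $\omega\ge\omega_1$.

Let now $\omega\le\omega_1$ and $r=r(\omega)$. On $[x_0,\ell[$ take
$\xi=\xi_\omega$. For $x\ge\ell$, let $\xi$ solve
\[
\xi'=2(p-\omega)\xi+r(1+\xi^2),\qquad
\xi(\ell)=\xi_0:=\eta\sqrt{q_\ell}\,\xi_\omega(\ell).
\]
Then $\xi e^{-2\phi}$ is continuous at $\ell$. By \eqref{M2} and \eqref{PH},
\begin{equation}\label{xi0}
\xi_0\le\eta P(s)/H,\qquad\text{and}\qquad r\xi_0\le\omega/4\ \text{ if }s\ge1 .
\end{equation}
We claim that $\xi$ exists up to $2\ell$ and that $\xi(2\ell)\le1$. Granting
this, we continue it by $\xi(x)=1/\xi(4\ell-x)$. This preserves \eqref{xi}, and
any jump at $2\ell$ is upward. Lemma \ref{lemV} then gives \eqref{W2}.

\medskip\noindent\emph{Case $p\le\omega-r$.}
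Once $\xi\le1$, it stays so, because the right hand side of the equation is
$\le0$ at $\xi=1$. We may thus assume that $\xi_0>1$. Then $\eta P(s)>H\ge1$.
For small $\eta$ this forces $s\ge1$ and $P(s)\le e^{s/2}$. It follows that
$e^{2p\ell}\le H\le e^{s/2}$, so $p\le\omega/4$. As long as $1\le\xi\le\xi_0$,
we get
\[
\xi'\le\Big(-\frac{3\omega}2+2r\xi_0\Big)\xi\le-\omega\xi .
\]
Since $\xi_0\le e^{\omega\ell/2}$, the function $\xi$ reaches $1$ before
$x=2\ell$.

\medskip\noindent\emph{Case $p>\omega-r$.}
Now $p\ell>(1-\vartheta)s>0$, and so $e^{2p\ell}=\eta H$. As long as $\xi\le1$
and $x\le2\ell$, we have $\xi'\le2(p-\omega)\xi+2r$. By \eqref{PH} and
\eqref{xi0},
\begin{align*}
\xi&\le(\xi_0+2r\ell)\max(1,e^{2p\ell-2s})\\
&\le2\eta P(s)\max(e^{-2p\ell},e^{-2s})\le2\eta P(s)e^{-2(1-\vartheta)s}.
\end{align*}
The last quantity also bounds $\xi_0$. For small $\eta$ it is less than $1$ for
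all $s\ge0$. Hence $\xi<1$ on $[\ell,2\ell]$, and the claim is proved.

\medskip
So $\phi$ is admissible. By Proposition \ref{propred}(b) and \eqref{M1},
\begin{align*}
N(t)\ge e^{2\phi(2\ell)-2\phi(x_0)}
&\ge\frac1C\,\frac{\ell}{q_\ell U(\ell)}\cdot\eta\sqrt{q_\ell}\cdot\eta H\\
&=\frac{\sqrt2\,\eta^2}{C\,r(1/\ell)U(\ell)}\ge\frac{c}{r(1/t)U(t)}\,,
\end{align*}
since $\ell\le t\le4\ell$. This covers all large $t$. For bounded $t$, the
example $A=0$ gives $N(t)\ge1$. It remains to recall that $N$ is attained by a
single semigroup. \qed

\appendix
\section{The Kreiss condition in discrete time}

For powers of an operator, the analogue of \eqref{Arn} is also proved in
\cite{Ar}, and examples with exponents close to $1$ are given in
\cite{STW,BoMu}. The sharp exponent is the same as in continuous time.

\begin{theo}
Let $K>1$ and let $T$ be a bounded operator on a Hilbert space with
$\|(z-T)^{-1}\|\le K/(|z|-1)$ for $|z|>1$. Then
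$\|T^n\|\le C_Kn^{1-\epsilon_K}$ for $n\ge1$. For every $K>1$ there is such an
operator with $\|T^n\|\ge c_Kn^{1-\epsilon_K}$, $n\ge1$, where $c_K>0$.
\end{theo}

\begin{proof}
Cauchy's formula on $|z|=2$ gives $\|T\|\le4K$. Let $\|v\|=1$, $T^nv\ne0$ and
$\rho_j=\|T^jv\|$. By Parseval's formula, convolution with
$(e^{-\omega j}T^j)_{j\ge0}$ on $\ell^2(\mathbb Z;\mathcal H)$ has norm at most
$K/(1-e^{-\omega})\le Ke^\omega/\omega$. Applying it to the sequences
$(f_jT^jv/\rho_j)_{0\le j<n}$, we get the same bound for the matrix
\[
\big(1_{j\le k}\,e^{-\omega(k-j)}\rho_k/\rho_j\big)_{0\le k,j<n}\,.
\]
Hence the weight $\phi(x)=\ln\rho_{[x]}$ on $[0,n]$ satisfies \eqref{W2} with
$r(\omega)=\omega e^{-2\omega}/K$. Here
$\epsilon(\omega)=\epsilon_K+\mathcal O(\omega)$, so
$U(n)\asymp n^{\epsilon_K}$. The upper bound follows from \eqref{goal}, with
$M=4K$.

For the lower bound, put $\omega_2=\min(1,(K-1)/2)$ and
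\[
r(\omega)=\frac{\omega}{K-\min(\omega,\omega_2)}\,.
\]
Again $U(n)\asymp n^{\epsilon_K}$. Choose $\alpha>0$ so small that
$e^\omega-1\le K(e^\omega-e^\alpha)$ for $\omega\ge\omega_2$. Theorem
\ref{th3}(b) and Proposition \ref{propred}(a) provide a continuous weight $\phi$
on $[0,n+1]$ satisfying \eqref{W2}, such that $\phi(x)-\alpha x$ is
non-increasing and $e^{\phi(n+1)-\phi(0)}\ge c\,n^{1-\epsilon_K}$.

Let $\phi_j=\int_j^{j+1}\phi\,dx$. Define $T_n$ on $\mathbb C^{n+1}$ by
$T_ne_j=e^{\phi_{j+1}-\phi_j}e_{j+1}$ for $0\le j<n$, and $T_ne_n=0$. Then
\[
\|T_n\|\le e^\alpha,\qquad
\|T_n^n\|=e^{\phi_n-\phi_0}\ge c\,e^{-2\alpha}n^{1-\epsilon_K}.
\]
For $|z|=e^\omega$ with $\omega\ge\omega_2$, the Kreiss condition follows from
the choice of $\alpha$. Let $0<\omega\le\omega_2$. By Jensen's inequality,
\[
\big(V_\omega(\phi)1_{[j,j+1]}\,\big|\,1_{[k,k+1]}\big)
\ge e^{\phi_k-\phi_j-\omega(k-j)},\quad j<k .
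\]
All entries being non-negative, we get
$\|\sum_{i\ge1}z^{-i}T_n^i\|\le1/r(\omega)=K/\omega-1$. Therefore
\[
\|(z-T_n)^{-1}\|\le\frac{Ke^{-\omega}}\omega\le\frac K{|z|-1}\,.
\]
The orthogonal sum of the $T_n$ has the required properties.
\end{proof}

\end{document}
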